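\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\langle}
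\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The master equation with controlled common noise]{Weak solutions to the master equation\\ of Lasry--Lions monotone games\\ with controlled common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness of weak solutions to the master equation of mean-field games (MFGs) in which the agents control their drift, their idiosyncratic volatility, and their exposure to the common noise. Both noises may degenerate. The costs are only continuous and satisfy a mildly strict form of Lasry--Lions monotonicity; no convexity is assumed. First, Minty's method gives relaxed equilibria adapted to the common noise. Next, we show that their value satisfies a local inequality of viscosity type. A second use of Minty's method, with finitely many test agents, shows that this inequality determines the value. Without strictness, the solution is a monotone graph. We close with the consistency with classical solutions and the convergence of open-loop Nash equilibria.
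\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Mean-field games (MFGs), which originate in the works of Lasry and Lions \cite{LL} and of Huang, Malham\'e, and Caines \cite{HMC}, describe equilibria among many small agents. If a common noise acts on all agents, their distribution is random, and the equilibrium is encoded by the master equation. In portfolio problems such as those in \cite{LZ,SZ}, each agent chooses how much of the common risk to bear. The state of an agent then follows
\begin{equation}\label{sde}
\mathrm{d}X_t=b(X_t,a_t)\dd t+\sigma(X_t,a_t)\dd W_t+\beta(X_t,a_t)\dd B_t,
\end{equation}
where $a_t$ is the action, $W$ is a private Brownian motion, and $B$ is the common one. The agent minimizes $\E[\int^T F(X_t,a_t,\rho_t)\dd t+G(X_T,m_T)]$, where $\rho_t$ is the distribution of states and actions in the population and $m_t$ is that of the states.

We study the master equation of this game on the torus $\Td$. Below, $\la\cdot,\cdot\ra$ pairs functions with measures, $P:Q=\operatorname{tr}(PQ^\top)$, and $D_m\psi(\xi)$ is the Lions derivative at the point $\xi$ (see \cite{CDLL}).

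\begin{problem}\label{P1}
Let $T>0$ and let $A$ be a compact metric space. Let $\cP$ and $\cQ$ be the spaces of probability measures on $\Td$ and on $\Td\times A$, with the weak topology, and let $\Gamma(m)$ be the set of $\rho\in\cQ$ with first marginal $m$. Let $b$, $\sigma$, and $\beta$ map $\Td\times A$ into $\R^d$, $\R^{d\times d}$, and $\R^{d\times k}$, and set $\Sigma=\sigma\sigma^\top+\beta\beta^\top$. Let $F:\cQ\to C(\Td\times A)$ and $G:\cP\to C(\Td)$. Find $U=U(t,x,m)$ such that $U(T,\cdot,m)=G(m)$ and, for every $(t,m)\in(0,T)\times\cP$, there is $\rho\in\Gamma(m)$ with
\begin{equation}\label{master}
\min_{a\in A}R_\rho(x,a)=0\quad\text{for all }x\in\Td,\qquad \la R_\rho,\rho\ra=0,
\end{equation}
where
\begin{align*}
R_\rho(x,a)&=\partial_tU+b(x,a)\cdot D_xU+\tfrac12\Sigma(x,a):D_x^2U+\cM^\rho U\\
&\quad+\int\beta(x,a)\beta(\xi,a')^\top:D_xD_mU(\xi)\dd\rho(\xi,a')+F(x,a,\rho),\\
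\cM^\rho U&=\int\Big(b(\xi,a)\cdot D_mU(\xi)+\tfrac12\Sigma(\xi,a):D_\xi D_mU(\xi)\Big)\dd\rho(\xi,a)\\
&\quad+\frac12\iint\beta(\xi,a)\beta(\xi',a')^\top:D^2_{mm}U(\xi,\xi')\dd\rho(\xi,a)\dd\rho(\xi',a').
\end{align*}
\end{problem}

The first condition in \eqref{master} is the Bellman equation of one agent. The second says that the population uses minimizing actions. If only the drift is controlled, $F=L(x,a)+f(x,m)$, and the minimizer is unique, then $\rho$ is determined by $m$ and $D_xU$, and we obtain the usual master equation. If $\beta$ depends on $a$, then $\rho$ solves a fixed-point problem that involves $D_x^2U$ and $D_xD_mU$. The equation is then fully nonlinear, nonlocal, and of second order in $m$.

Under the monotonicity condition of Lasry and Lions, games with drift control have a rich global theory. Classical solutions are constructed in \cite{CDLL} for nondegenerate idiosyncratic noise and additive common noise, and in \cite{JM} for interactions through the controls. Less regular data are treated in \cite{MZ,LLMW}. In \cite{B1,B2}, Bertucci introduces monotone solutions, which need no derivative in $m$. In \cite{CS}, Cardaliaguet and Souganidis develop this notion for additive common noise without idiosyncratic noise. It is noted in \cite{CSS}, where equilibria with degenerate idiosyncratic noise are constructed, that this approach to the master equation does not seem to extend when such noise is present.

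Much less is known when volatilities are controlled. The equilibria in \cite{CDL} are for drift control, and those in \cite{BT} allow a controlled idiosyncratic volatility. Under convexity assumptions, one can use the maximum principle; see \cite{BH}. The closest results on the master equation are due to Mou, Zhang, and Zhou. In \cite{MZZ1}, they obtain global classical solutions for monotone games with a controlled idiosyncratic volatility, and in \cite{MZZ2}, they give a local theory for general master equations. To our knowledge, it has remained open whether Lasry--Lions monotonicity makes Problem~\ref{P1} globally well posed when $\beta$ depends on the action.

We answer this question in a class of weak solutions. Classical solutions cannot be expected here, since Problem~\ref{P1} contains degenerate Bellman equations. Our starting point is the method of Ferreira, Gomes, and Tada \cite{FGT} (see also \cite{FG}). They write a time-dependent MFG as a single monotone variational inequality and use Minty's device \cite{Mi} to move the nonlinearity onto the test functions, so that weak compactness suffices. With common noise, it is compactness in the random variable that is missing, and the same idea applies. Our main point is that it also yields uniqueness for the master equation.

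\begin{notation}
A mixed action is an element $\alpha$ of $\cP(A)$, the space of probability measures on $A$. For any function $h(x,a)$, including $\Sigma$, we write $h(x,\alpha)=\int h(x,a)\dd\alpha(a)$.

We consider $N$ test agents with positions $y_1,\dots,y_N\in\Td$, mixed actions $\alpha=(\alpha_1,\dots,\alpha_N)$, and weights $w_1,\dots,w_N\geq0$. A further variable, $y_0=z\in\R^k$, records the common noise. We set $y=(y_0,\dots,y_N)$ and
\[
\nu_y=\sum_{i=1}^Nw_i\delta_{y_i},\qquad \eta_{y,\alpha}=\sum_{i=1}^Nw_i\,\delta_{y_i}\otimes\alpha_i .
\]
Let $(b_i,\Sigma_i,\beta_i)=(b,\Sigma,\beta)(y_i,\alpha_i)$ for $i\geq1$, and let $(b_0,\Sigma_0,\beta_0)=(0,I_k,I_k)$. For $\psi=\psi(t,m,y)$, define
\begin{align*}
\cL^\alpha\psi&=\sum_{i=0}^N\Big(b_i\cdot D_{y_i}\psi+\tfrac12\Sigma_i:D^2_{y_iy_i}\psi\Big)+\frac12\sum_{0\leq i\neq j\leq N}\beta_i\beta_j^\top:D^2_{y_iy_j}\psi,\\
\cL^{\rho,\alpha}\psi&=\cL^\alpha\psi+\cM^\rho\psi+\sum_{i=0}^N\int\beta_i\beta(\xi,a)^\top:D_{y_i}D_m\psi(\xi)\dd\rho(\xi,a).
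\end{align*}
A function is \emph{cylindrical} if it has the form $h(t,\la e_1,m\ra,\dots,\la e_n,m\ra,y)$ with $e_j\in C^\infty(\Td)$ and $h\in C_b^\infty$. It is \emph{regular} if it is a uniform limit of cylindrical functions, together with $\partial_t$ and all the derivatives that appear in $\cL^{\rho,\alpha}$.
\end{notation}

\begin{definition}\label{def}
Let $\cU$ assign to each $(t,m)\in[0,T]\times\cP$ a nonempty subset of $C(\Td)$, and suppose that its graph is compact. We call $\cU$ a weak solution to Problem~\ref{P1} if the following conditions hold.
\begin{itemize}
\item[(D1)] $\cU(T,m)=\{G(m)\}$ for all $m\in\cP$.
\item[(D2)] For any $N\geq1$ and any weights, set
\begin{equation}\label{Phi}
\Phi(t,m,y)=\min_{u\in\cU(t,m)}\la u,m-\nu_y\ra .
\end{equation}
If $\psi$ is regular and $\Phi-\psi$ has a local minimum at $(t,m,y)$ with $0<t<T$, then for each $\alpha\in\cP(A)^N$ there is $\rho\in\Gamma(m)$ such that
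\begin{equation}\label{D2}
(\partial_t+\cL^{\rho,\alpha})\psi(t,m,y)+\la F(\rho),\rho-\eta_{y,\alpha}\ra\leq0 .
\end{equation}
\end{itemize}
A continuous weak solution is a function $U\in C([0,T]\times\Td\times\cP)$ for which $\cU(t,m)=\{U(t,\cdot,m)\}$ is a weak solution.
\end{definition}

The function $\Phi$ compares the cost of the population with that of the test agents. Testing at minima of $\la U,m-\nu\ra$ is Bertucci's idea \cite{B1,B2}. The new feature is that $\nu$ consists of finitely many controlled particles, whose positions are variables of the test function. Because of this, our uniqueness proof needs a comparison principle only in finite dimensions.

\begin{theorem}\label{T1}
Suppose that Assumptions~\ref{A1}--\ref{A3} hold. Then Problem~\ref{P1} has exactly one continuous weak solution $U$. For all $t<T$ and $m\in\cP$, the function $U(t,\cdot,m)$ is the value of every equilibrium starting from $(t,m)$.
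\end{theorem}

Assumption~\ref{A3} is a mild strictness condition, and Remark~\ref{sharp} shows that it cannot be dropped from Theorem~\ref{T1}. With monotonicity alone, we have the following result.

\begin{theorem}\label{T2}
Suppose that Assumptions~\ref{A1} and \ref{A2} hold. Then Problem~\ref{P1} has a weak solution. If $\cU$ and $\cU'$ are weak solutions and $t\in(0,T]$, then
\begin{equation}\label{related}
\la u-u',m-m'\ra\geq0\quad\text{for all }m,m'\in\cP,\ u\in\cU(t,m),\ u'\in\cU'(t,m').
\end{equation}
Moreover, for $m$ in a residual subset of $\cP$, all elements of $\cU(t,m)\cup\cU'(t,m)$ agree up to additive constants. For two continuous weak solutions, this holds for every $m$.
\end{theorem}

Both proofs rely on an auxiliary problem, which defines equilibria. A \emph{control from} $(t_0,m_0)$ consists of a filtered probability space, a continuous adapted process $(B,X)$ in $\R^k\times\Td$, and a progressively measurable process $\alpha$ in $\cP(A)$. We require that $B_{t_0}=0$, that $X_{t_0}$ has law $m_0$, and that
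\begin{equation}\label{mp}
\varphi(B_t,X_t)-\int_{t_0}^t\cL^{\alpha_s}\varphi(B_s,X_s)\dd s\quad\text{is a martingale for all }\varphi\in C_b^\infty(\R^k\times\Td).
\end{equation}
These are the relaxed controls of \cite{EKNJ}, and solutions of \eqref{sde} correspond to $\alpha_t=\delta_{a_t}$. The \emph{flow} of a control is the pair
\[
\rho_t=\E[\delta_{X_t}\otimes\alpha_t\mid B],\qquad m_t=\E[\delta_{X_t}\mid B],
\]
which we denote simply by $\rho$. Since $B$ is a Brownian motion for the given filtration, the flow is an adapted process on Wiener space. We choose $\rho$ progressively measurable and $m$ continuous. Let $\cK(t_0,m_0)$ be the set of flows of controls from $(t_0,m_0)$.

A \emph{cost} is a pair $c=(f,g)$ on Wiener space, where $f$ is a progressively measurable process in $C(\Td\times A)$, $g$ is a random element of $C(\Td)$, and $\|c\|:=\E[\int_{t_0}^T\|f_t\|_\infty\dd t+\|g\|_\infty]$ is finite. We denote the space of costs by $\cY$ and set
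\[
\lla c,\rho\rra=\E\Big[\int_{t_0}^T\la f_t,\rho_t\ra\dd t+\la g,m_T\ra\Big],\qquad
V_{t_0}[c](x)=\inf_{\rho\in\cK(t_0,\delta_x)}\lla c,\rho\rra .
\]
Finally, $\FF(\rho)=\big((F(\rho_t))_t,G(m_T)\big)$ is the cost generated by the flow $\rho$.

\begin{problem}\label{P2}
Given $(t_0,m_0)\in[0,T)\times\cP$, find $\rho\in\cK(t_0,m_0)$ such that
\[
\lla\FF(\rho),\eta-\rho\rra\geq0\quad\text{for all }\eta\in\cK(t_0,m_0).
\]
\end{problem}

We call a solution an \emph{equilibrium} and $V_{t_0}[\FF(\rho)]$ its \emph{value}. These equilibria are strong in the terminology of \cite{CDL}: the distribution of the agents is a function of the common noise alone.

\begin{theorem}\label{T3}
Suppose that Assumptions~\ref{A1} and \ref{A2} hold. Then Problem~\ref{P2} has a solution for every $(t_0,m_0)$.
\end{theorem}

Section~\ref{Sass} lists the assumptions, and Section~\ref{Scontrol} treats the problem of a single agent. The central estimate, Proposition~\ref{key}, is in Section~\ref{Skey}. The three theorems are proved in Sections~\ref{ST3} and \ref{ST1}, where we also show that $U$ depends continuously on the data. Section~\ref{Sreg} compares weak and classical solutions, and Section~\ref{Sfinal} identifies $U$ as the limit of $N$-player games with ordinary controls.

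\section{Assumptions}\label{Sass}

The first assumption concerns regularity. It involves neither ellipticity nor convexity.

\begin{hyp}\label{A1}
The maps $b$, $\sigma$, and $\beta$ are continuous, and they are Lipschitz in $x$ uniformly in $a$. The maps $F$ and $G$ are continuous.
\end{hyp}

The second is the Lasry--Lions condition, in the form that allows interactions through the actions.

\begin{hyp}\label{A2}
For all $\rho,\rho'\in\cQ$ and $m,m'\in\cP$,
\[
\la F(\rho)-F(\rho'),\rho-\rho'\ra\geq0\quad\text{and}\quad\la G(m)-G(m'),m-m'\ra\geq0 .
\]
\end{hyp}

The third is weaker than strict monotonicity.

\begin{hyp}\label{A3}
Equality in the first inequality of Assumption~\ref{A2} implies $F(\rho)=F(\rho')$. Equality in the second implies $G(m)=G(m')$.
\end{hyp}

For example, the conditions on $F$ hold for
\[
F(x,a,\rho)=L(x,a)+\big(\kappa*h_0(\kappa*m)\big)(x)+\sum_{j=1}^nh_j(\la e_j,\rho\ra)\,e_j(x,a),
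\]
where $m$ is the first marginal of $\rho$, all functions are continuous, $\kappa$ is even, and $h_0,\dots,h_n$ are nondecreasing.

\begin{remark}
Under Assumptions~\ref{A1}--\ref{A3}, for each $\delta>0$ there is $C_\delta$ such that
\begin{equation}\label{strict}
\|F(\rho)-F(\rho')\|_\infty\leq\delta+C_\delta\la F(\rho)-F(\rho'),\rho-\rho'\ra\quad\text{for all }\rho,\rho'\in\cQ,
\end{equation}
and likewise for $G$. Indeed, the pairing is continuous and positive on the compact set where the left-hand side is at least $\delta$.
\end{remark}

\begin{remark}\label{sharp}
Let $A=\{0,1\}$, let $b$, $\sigma$, $\beta$, and $G$ vanish, and let $F(x,a,\rho)=\rho(\Td\times\{1\})$. Assumptions~\ref{A1} and \ref{A2} hold, and $U=\theta(T-t)$ solves \eqref{master} for each $\theta\in[0,1]$. By Proposition~\ref{consistent}, these functions are weak solutions. Thus, the additive constants in Theorem~\ref{T2} do occur.
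\end{remark}

\section{A control problem with random costs}\label{Scontrol}

Assumption~\ref{A1} is in force from now on. We first state the results on finite-dimensional control that we use.

\begin{theorem}\label{classical}
Let $Z$ be a finite product of circles, $\Lambda$ a compact metric space, and $S>0$. Consider a controlled diffusion $Y$ on $Z$, with generator $\mathcal G^\lambda$, whose drift and volatility are continuous on $Z\times\Lambda$ and Lipschitz in the state uniformly in $\lambda\in\Lambda$. Given $\ell\in C(Z\times\Lambda)$ and $h\in C(Z)$, let $v(t,y)$ be the infimum of
\[
\E\Big[\int_t^S\ell(Y_r,\lambda_r)\dd r+h(Y_S)\Big],\qquad Y_t=y,
\]
over all filtered probability spaces and progressively measurable controls.
\begin{itemize}
\item[(a)] The function $v$ is continuous, and the infimum is the same over controls adapted to the driving Brownian motion. If $Y_t$ is random, the expected cost is at least $\E v(t,Y_t)$.
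\item[(b)] The function $v$ is the only continuous viscosity solution of $-\partial_tv-\min_\lambda\{\mathcal G^\lambda v+\ell(\cdot,\lambda)\}=0$ in $(0,S)\times Z$ with $v(S,\cdot)=h$. Any bounded upper semicontinuous subsolution $\Psi$ with $\Psi(S,\cdot)\leq h$ satisfies $\Psi\leq v$ in $(0,S]\times Z$.
\item[(c)] The function $v$ is a uniform limit of smooth functions $\varphi$ such that $\partial_t\varphi+\mathcal G^\lambda\varphi+\ell(\cdot,\lambda)\geq0$ in $[0,S]\times Z$ for all $\lambda$.
\end{itemize}
\end{theorem}

For (a) and (b), see \cite[Chapters IV and V]{FS} and \cite[Section 8]{CIL}. Part (c) is Krylov's method of shaking the coefficients \cite{Kr}; see also \cite{BJ}. Where these references assume Lipschitz costs, the case of continuous costs follows by uniform approximation. Approximating $\Psi(S,\cdot)$ from above by continuous functions, we deduce from (a) and (b) that every bounded upper semicontinuous subsolution satisfies
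\begin{equation}\label{subopt}
\E\Psi(t,Y_t)\leq\E\Big[\int_t^S\ell(Y_r,\lambda_r)\dd r+\Psi(S,Y_S)\Big],\qquad 0<t<S,
\end{equation}
along every controlled process.

Mixed actions fit into this framework. Set $\hat\sigma(x,\alpha)=\big(\Sigma(x,\alpha)-\beta(x,\alpha)\beta(x,\alpha)^\top\big)^{1/2}$. Then $\hat\sigma=(Q^*Q)^{1/2}$, where $Q=Q(x,\alpha):\R^d\to L^2(\alpha;\R^{d+k})$ is given by
\[
(Qp)(a)=\big(\sigma(x,a)^\top p,\ (\beta(x,a)-\beta(x,\alpha))^\top p\big).
\]
The map $Q\mapsto(Q^*Q)^{1/2}$ is $\sqrt2$-Lipschitz for the Hilbert--Schmidt norm \cite{AY}. Hence, $\hat\sigma$ is Lipschitz in $x$ uniformly in $\alpha$. It is also jointly continuous. By martingale representation, \eqref{mp} is equivalent, on an extension of the probability space, to
\begin{equation}\label{sde2}
\mathrm{d}X_t=b(X_t,\alpha_t)\dd t+\hat\sigma(X_t,\alpha_t)\dd W_t+\beta(X_t,\alpha_t)\dd B_t,
\end{equation}
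where $(W,B)$ is a Brownian motion in $\R^{d+k}$.

We call a cost \emph{simple} if there are times $t_0<t_1<\dots<t_n=T$ such that, with $\zeta_j=(B_{t_1},\dots,B_{t_j})$,
\[
f_t=f^j(\zeta_j,x,a)\quad\text{for }t\in[t_j,t_{j+1}),\qquad g=g(\zeta_n,x),
\]
where the functions $f^j$ and $g$ are continuous and have a common period in all the Brownian coordinates. Simple costs are dense in $\cY$. To see this, approximate by adapted step processes, then approximate their values by bounded continuous functions of finitely many earlier values of $B$, and finally truncate and periodize with a large period.

For a simple cost, we define $v^j(t,\zeta,z,x)$ by backward induction, starting from $v^n=g$. Namely, $v^j$ is the function of Theorem~\ref{classical} with $S=t_{j+1}$, generator $\cL^\alpha$ in $(z,x)$, running cost $f^j$, and terminal condition
\begin{equation}\label{junction}
v^j(t_{j+1},\zeta,z,x)=v^{j+1}(t_{j+1},(\zeta,z),z,x).
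\end{equation}
Here, $\zeta$ is a state variable that does not move, and $(\zeta,z)$ is taken modulo the period. The generator and the running cost are affine in $\alpha$. Thus, by Theorem~\ref{classical}(b), we obtain the same $v^j$ from \eqref{sde} with $\Lambda=A$ and from \eqref{sde2} with $\Lambda=\cP(A)$.

For $s\in(t_0,T]$ and a path $\omega$ on $[t_0,s]$, let $c^{s,\omega}$ be the cost on $[s,T]$ obtained by fixing the past of $B$ equal to $\omega$. For $s=T$, we understand that $V_T[c^{T,B}]=g$.

\begin{lemma}\label{dpp}
Let $c,c'\in\cY$. Then $V_{t_0}[c]\in C(\Td)$ and $\|V_{t_0}[c]-V_{t_0}[c']\|_\infty\leq\|c-c'\|$. The infimum defining $V_{t_0}[c](x)$ is the same over solutions of \eqref{sde} with $a$ adapted to $(W,B)$. Moreover, for $m\in\cP$ and $s\in(t_0,T]$,
\begin{equation}\label{dppeq}
\la V_{t_0}[c],m\ra=\inf\E\Big[\int_{t_0}^sf_t(X_t,\alpha_t)\dd t+V_s[c^{s,B}](X_s)\Big],
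\end{equation}
where the infimum is over controls from $(t_0,m)$. In particular, $\la V_{t_0}[c],m\ra=\inf_{\rho\in\cK(t_0,m)}\lla c,\rho\rra$.
\end{lemma}

\begin{proof}
The Lipschitz bound is immediate from the definition. Applied at time $s$, it shows that the right-hand side of \eqref{dppeq} is also $1$-Lipschitz in $c$. Hence, we may assume that $c$ is simple and, after refining the partition, that $s=t_j$.

Applying Theorem~\ref{classical}(a) on successive intervals, we obtain, for every control from $(t_0,m)$,
\[
\la v^0(t_0,0,\cdot),m\ra\leq\E\Big[\int_{t_0}^{t_j}f_t(X_t,\alpha_t)\dd t+v^j(t_j,\zeta_j,B_{t_j},X_{t_j})\Big].
\]
Equality can be approached with solutions of \eqref{sde}. Indeed, on each interval, the cost of a fixed control is uniformly continuous in the initial state, uniformly in the control. Thus, it suffices to split the state space into finitely many small cells and to use on each cell a control that is adapted to the increments of $(W,B)$ and nearly optimal for one of its points. The case $j=n$ gives $V_{t_0}[c]=v^0(t_0,0,\cdot)$. The same argument, started at $t_j$, gives $V_{t_j}[c^{t_j,B}]=v^j(t_j,\zeta_j,B_{t_j},\cdot)$. All the assertions follow.
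\end{proof}

\begin{lemma}\label{compact}
The set $\cK(t_0,m_0)$ is nonempty and convex. Every sequence in it has a subsequence $\rho^n$ for which there is $\rho\in\cK(t_0,m_0)$ with $\lla c,\rho^n\rra\to\lla c,\rho\rra$ for all $c\in\cY$.
\end{lemma}

\begin{proof}
The laws of $(B,X,\alpha_t(\mathrm{d}a)\mathrm{d}t)$ satisfying \eqref{mp} with the given initial law form a nonempty, convex, and weakly compact set \cite{EKNJ}. The law of $B$ is fixed, so the flow is an affine function of this law. If $c$ is simple, then $\lla c,\rho\rra=\E[\int f_t(X_t,\alpha_t)\dd t+g(X_T)]$ is the integral of a bounded continuous functional. The general case follows by density, because $|\lla c,\rho\rra|\leq\|c\|$.
\end{proof}

The last lemma of this section identifies $\cL^{\rho,\alpha}$ as the joint generator of the population and the test agents.

\begin{lemma}\label{ito}
Let $\rho\in\cK(t_0,m_0)$, and fix $y$ and $\alpha\in\cP(A)^N$. Let $Y^0=y_0+B$. For $i\geq1$, let $Y^i$ solve \eqref{sde2} from $y_i$, with the constant action $\alpha_i$ and its own independent noise $W^i$. Set $\Xi_t=(t,m_t,Y_t)$. Then, for regular $\psi$,
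\[
\E\psi(\Xi_s)-\psi(\Xi_{t_0})=\E\int_{t_0}^s(\partial_t+\cL^{\rho_t,\alpha})\psi(\Xi_t)\dd t .
\]
Moreover, $\Xi$ leaves a given neighborhood of $\Xi_{t_0}$ before time $t_0+h$ with probability $O(h^2)$.
\end{lemma}

\begin{proof}
Let $e\in C^\infty(\Td)$. Conditioning It\^o's formula for $e(X_t)$ on $B$ gives the stochastic Fokker--Planck equation
\[
\mathrm{d}\la e,m_t\ra=\la b\cdot De+\tfrac12\Sigma:D^2e,\rho_t\ra\dd t+\la\beta^\top De,\rho_t\ra\cdot\mathrm{d}B_t .
\]
The identity follows from It\^o's formula if $\psi$ is cylindrical, and by approximation if $\psi$ is regular. Each neighborhood of $m_0$ contains one defined by finitely many smooth moments. These moments and $Y$ are It\^o processes with bounded coefficients, so the last assertion follows from the Burkholder--Davis--Gundy inequality with exponent four.
\end{proof}

\section{Properties of weak solutions}\label{Skey}

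In this section, we turn the local condition (D2) into an inequality that can be tested with arbitrary flows and costs. For finite nonnegative measures $\eta$ and $\nu$ and continuous functions $f$ and $g$, set
\[
\widehat F(\eta,f)=\max_{\rho\in\cQ}\big\{\la f,\rho\ra+\la F(\rho),\eta-\rho\ra\big\},\qquad
\widehat G(\nu,g)=\max_{m\in\cP}\big\{\la g,m\ra+\la G(m),\nu-m\ra\big\}.
\]
These are the Fitzpatrick functions \cite{Fi} of $F$ and $G$. They are continuous, and they are $1$-Lipschitz in the second argument.

\begin{proposition}\label{key}
Let $\cU$ be a weak solution to Problem~\ref{P1}, let $t_0\in(0,T)$, and let $c=(f,g)\in\cY$. Let $(\eta_t,\nu_t)$ be a finite linear combination, with nonnegative coefficients, of flows that start at time $t_0$ from arbitrary initial laws. Then, for all $m\in\cP$ and $u\in\cU(t_0,m)$,
\begin{equation}\label{keyeq}
\la V_{t_0}[c],m\ra+\la u,\nu_{t_0}-m\ra\leq\E\Big[\int_{t_0}^T\widehat F(\eta_t,f_t)\dd t+\widehat G(\nu_T,g)\Big].
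\end{equation}
\end{proposition}

\begin{proof}
Both sides are continuous in $c$, so we assume that $c$ is simple. Let $v^j$ be the functions in \eqref{junction}.

\smallskip
\emph{Step 1: elimination of the measure variable.}
Fix $N$, the weights, and $j<n$, and let $\Phi$ be given by \eqref{Phi}. Because the graph of $\cU$ is compact, $\Phi$ is bounded and lower semicontinuous. Let $\varphi(t,\zeta,z,x)$ be one of the smooth approximations of $v^j$ from Theorem~\ref{classical}(c), and set
\[
\Psi(t,\zeta,y)=\max_{m\in\cP}\big\{\la\varphi(t,\zeta,y_0,\cdot),m\ra-\Phi(t,m,y)\big\}.
\]
This function is bounded, upper semicontinuous, and periodic in $(\zeta,y_0)$. We claim that it is a viscosity subsolution of
\begin{equation}\label{finite}
-\partial_t\Psi-\min_{\alpha\in\cP(A)^N}\big\{\cL^\alpha\Psi+\widehat F(\eta_{y,\alpha},f^j(\zeta,\cdot))\big\}=0,\qquad 0<t<t_{j+1}.
\end{equation}

Let $\chi$ be smooth, and suppose that $\Psi-\chi$ has a local maximum at $(\bar t,\bar\zeta,\bar y)$. Let $\bar m$ attain the maximum that defines $\Psi$ there. Set
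\[
\psi(t,m,y)=\la\varphi(t,\bar\zeta,y_0,\cdot),m\ra-\chi(t,\bar\zeta,y).
\]
After a cutoff in time away from $\bar t$, this function is regular, as one sees by expanding $\varphi$ in a Fourier series in $x$. Near $\bar t$, we have $\Phi-\psi\geq\chi-\Psi$, with equality at $(\bar t,\bar m,\bar y)$. Thus, $\Phi-\psi$ has a local minimum there. Fix $\alpha$, and let $\rho\in\Gamma(\bar m)$ be given by (D2). Since $\la\varphi,m\ra$ is linear in $m$ and independent of $y_1,\dots,y_N$,
\[
(\partial_t+\cL^{\rho,\alpha})\la\varphi,m\ra=\int(\partial_t+\cL^{\delta_a})\varphi(\bar t,\bar\zeta,\bar y_0,x)\dd\rho(x,a)\geq-\la f^j,\rho\ra .
\]
Therefore, \eqref{D2} yields
\[
(\partial_t+\cL^\alpha)\chi\geq-\la f^j,\rho\ra+\la F(\rho),\rho-\eta_{\bar y,\alpha}\ra\geq-\widehat F(\eta_{\bar y,\alpha},f^j)
\]
at $(\bar t,\bar\zeta,\bar y)$. As $\alpha$ is arbitrary, the claim follows.

\smallskip
\emph{Step 2: the inequality for finitely many agents.}
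Let $(Y^i,\alpha^i)$, $1\leq i\leq N$, solve \eqref{sde2} on one filtered space that carries a Brownian motion $(B,W^1,\dots,W^N)$, and let $Y^0=B$. Equation \eqref{finite} is the Bellman equation of this system, with $\Lambda=\cP(A)^N$. Hence, \eqref{subopt} holds for $\Psi$ on $[t_j,t_{j+1}]$, with $\zeta=\zeta_j$. Letting $\varphi\to v^j$ uniformly, we obtain the same inequality for
\[
\Psi^j(t,\zeta,y)=\max_{m\in\cP}\big\{\la v^j(t,\zeta,y_0,\cdot),m\ra-\Phi(t,m,y)\big\}.
\]
We add these inequalities over $j$. By \eqref{junction}, the intermediate terms cancel. By (D1), the final term is $\widehat G(\nu_{Y_T},g)$. The initial term is at least $\la V_{t_0}[c],m\ra+\la u,\nu_{Y_{t_0}}-m\ra$. Thus,
\begin{equation}\label{keyN}
\la V_{t_0}[c],m\ra+\E\la u,\nu_{Y_{t_0}}-m\ra\leq\E\Big[\int_{t_0}^T\widehat F(\eta_{Y_t,\alpha_t},f_t)\dd t+\widehat G(\nu_{Y_T},g)\Big].
\end{equation}

\smallskip
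\emph{Step 3: passage to flows.}
Write $\eta=\sum_l\lambda_l\eta^l$, and choose for each $\eta^l$ a control in the form \eqref{sde2}. Take $M$ copies of each control, all conditionally independent given $B$, and give each copy of the $l$th control the weight $\lambda_l/M$. For each copy, the conditional law given $B$ of its past up to time $t$ depends only on the past of $B$. Also, the future increments of $W^i$ are independent of that past and of $B$, jointly. Hence, $(B,W^1,\dots,W^N)$ is a Brownian motion for the joint filtration, and \eqref{keyN} applies.

We have $\E\nu_{Y_{t_0}}=\nu_{t_0}$. For $e\in C(\Td\times A)$ and a.e.~$t$, the variable $\la e,\eta_{Y_t,\alpha_t}\ra$ has conditional mean $\la e,\eta_t\ra$ given $B$, and conditional variance at most $C\|e\|_\infty^2/M$. Covering the compact set $F(\cQ)$ with finitely many small balls, we get
\[
\E\big|\widehat F(\eta_{Y_t,\alpha_t},f_t)-\widehat F(\eta_t,f_t)\big|\leq\E\max_{\rho\in\cQ}\big|\la F(\rho),\eta_{Y_t,\alpha_t}-\eta_t\ra\big|\to0
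\]
as $M\to\infty$, boundedly in $t$. The terminal term is treated in the same way. Thus, \eqref{keyN} gives \eqref{keyeq}.
\end{proof}

Finite systems of particles have been used before in comparison arguments for Bellman equations on spaces of measures; see \cite{CGKPR}. In the proof above, $m$ is never discretized, and no estimate uniform in $N$ is needed.

Next, we test with an equilibrium. The argument is of weak--strong type; see \cite{FGM} for results of this type for MFG systems.

\begin{corollary}\label{cor}
Suppose that Assumptions~\ref{A1} and \ref{A2} hold. Let $\cU$ be a weak solution, let $t_0\in(0,T)$, and let $\bar\rho$ be an equilibrium from $(t_0,\bar m)$ with value $\bar u$. Then
\begin{equation}\label{minty}
\la u-\bar u,m-\bar m\ra\geq0\quad\text{for all }m\in\cP\text{ and }u\in\cU(t_0,m).
\end{equation}
If Assumption~\ref{A3} also holds, then every $u\in\cU(t_0,\bar m)$ satisfies $u\leq\bar u$, with equality on the support of $\bar m$.
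\end{corollary}

\begin{proof}
Let $c=\FF(\bar\rho)$. By Lemma~\ref{dpp}, $\lla c,\bar\rho\rra=\la\bar u,\bar m\ra$. Let $\theta$ be either $-\bar\rho$ or a flow in $\cK(t_0,\delta_x)$, and let $\theta^0$ be $-\bar m$ or $\delta_x$, respectively. For $\eps\in[0,1)$, the combination $\eta=\bar\rho+\eps\theta$ is admissible in Proposition~\ref{key}. Moreover,
\begin{equation}\label{gap}
\widehat F(\eta_t,F(\bar\rho_t))-\la F(\bar\rho_t),\eta_t\ra
=\max_{\rho\in\cQ}\big\{\eps\la F(\rho)-F(\bar\rho_t),\theta_t\ra-\la F(\rho)-F(\bar\rho_t),\rho-\bar\rho_t\ra\big\},
\end{equation}
and similarly for $G$.

For $\eps=0$, the right-hand side of \eqref{gap} vanishes by Assumption~\ref{A2}. Then \eqref{keyeq} reads $\la\bar u,m\ra+\la u,\bar m-m\ra\leq\la\bar u,\bar m\ra$, which is \eqref{minty}.

Under Assumption~\ref{A3}, fix $\delta>0$ and choose $\eps\in(0,1)$ with $\eps C_\delta\leq1$. By \eqref{strict}, the right-hand side of \eqref{gap} is at most $\eps\delta$. Thus, \eqref{keyeq} with $m=\bar m$ gives
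\[
\la\bar u,\bar m\ra+\eps\la u,\theta^0\ra\leq\la\bar u,\bar m\ra+\eps\lla c,\theta\rra+(T+1)\eps\delta .
\]
Since $\delta$ is arbitrary, $\la u,\theta^0\ra\leq\lla c,\theta\rra$. Minimizing over $\theta\in\cK(t_0,\delta_x)$, we get $u(x)\leq\bar u(x)$. Taking $\theta=-\bar\rho$, we get $\la u,\bar m\ra\geq\la\bar u,\bar m\ra$. Both functions are continuous, so they agree on the support of $\bar m$.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{ST3}

We follow the scheme of \cite{FGT}: we solve approximate problems that retain monotonicity, and we pass to the limit in Minty's form of the inequality. Here, a finite-dimensional restriction takes the place of the elliptic regularization.

\begin{proof}[Proof of Theorem~\ref{T3}]
Write $\cK=\cK(t_0,m_0)$. We say that flows converge \emph{strongly} if $\rho_t$ converges in measure with respect to $(t,\omega)$ and $m_T$ converges in probability. This defines a separable metrizable topology on $\cK$. By dominated convergence, $\FF:\cK\to\cY$ is continuous for it. Let $(\eta^j)_{j\geq1}$ be strongly dense in $\cK$.

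For $\lambda$ in the unit simplex of $\R^n$, set $\rho^\lambda=\sum_{j\leq n}\lambda_j\eta^j$. The map $\lambda\mapsto(\lla\FF(\rho^\lambda),\eta^j\rra)_{j\leq n}$ is continuous. A variational inequality for a continuous map on a compact convex subset of $\R^n$ has a solution \cite{HS}. Thus, there is $\rho^n\in\cK$ with $\lla\FF(\rho^n),\eta^j-\rho^n\rra\geq0$ for $j\leq n$. By Assumption~\ref{A2},
\[
\lla\FF(\eta^j),\eta^j-\rho^n\rra\geq\lla\FF(\rho^n),\eta^j-\rho^n\rra\geq0\qquad\text{for }j\leq n .
\]
The left-hand side is affine in $\rho^n$. Hence, Lemma~\ref{compact} gives $\rho\in\cK$ such that $\lla\FF(\eta),\eta-\rho\rra\geq0$ for $\eta=\eta^j$ and, by density, for all $\eta\in\cK$. Finally, we replace $\eta$ by $\rho+\tau(\eta-\rho)$, divide by $\tau\in(0,1)$, and let $\tau\to0$. Since $\FF$ is strongly continuous, $\rho$ solves Problem~\ref{P2}.
\end{proof}

\section{Proofs of Theorems~\ref{T1} and \ref{T2}}\label{ST1}

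We begin by showing that the equilibria define a continuous function that is consistent in time.

\begin{lemma}\label{value}
Suppose that Assumptions~\ref{A1}--\ref{A3} hold. Then all equilibria from $(t,m)$ have the same value, which we denote by $U(t,\cdot,m)$. Set $U(T,\cdot,m)=G(m)$. The functions $U(t,\cdot,\cdot)$, $t\in[0,T]$, are uniformly bounded and equicontinuous, and $m\mapsto U(t,\cdot,m)$ is monotone.
\end{lemma}

\begin{proof}
The sets $F(\cQ)$ and $G(\cP)$ are compact, so their elements have a common bound and a common concave modulus of continuity. Two solutions of \eqref{sde} with the same action process and initial points $x$ and $x'$ satisfy $\E\sup_t|X_t-X'_t|\leq C|x-x'|$. Hence, all values of equilibria lie in one compact subset of $C(\Td)$.

Let $\rho$ and $\rho'$ be equilibria from $(t,m)$ and $(t,m')$, with costs $c$ and $c'$ and values $u$ and $u'$. By Lemma~\ref{dpp}, $\lla c,\rho\rra=\la u,m\ra$ and $\lla c,\rho'\rra\geq\la u,m'\ra$, and similarly for $c'$. Therefore,
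\[
0\leq\lla c-c',\rho-\rho'\rra\leq\la u-u',m-m'\ra .
\]
By Lemma~\ref{dpp} and \eqref{strict}, for every $\delta>0$,
\[
\|u-u'\|_\infty\leq\|c-c'\|\leq(T+1)\delta+C_\delta\la u-u',m-m'\ra .
\]
If $m=m'$, this gives $u=u'$. In general, the last pairing tends to zero uniformly with the distance from $m$ to $m'$, because $u$ and $u'$ range over a compact set. This proves equicontinuity in $m$.
\end{proof}

\begin{lemma}\label{flow}
Suppose that Assumptions~\ref{A1}--\ref{A3} hold, and let $\rho$ be an equilibrium from $(t_0,m_0)$. Then, for $s\in(t_0,T]$,
\begin{align}
\la U(t_0,\cdot,m_0),m_0\ra&=\E\Big[\int_{t_0}^s\la F(\rho_t),\rho_t\ra\dd t+\la U(s,\cdot,m_s),m_s\ra\Big],\label{flow1}\\
U(t_0,x,m_0)&=\inf\E\Big[\int_{t_0}^sF(Y_t,\alpha_t,\rho_t)\dd t+U(s,Y_s,m_s)\Big],\label{flow2}
\end{align}
where the infimum is over controls $(B,Y,\alpha)$ from $(t_0,\delta_x)$. Moreover, $U$ is continuous.
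\end{lemma}

\begin{proof}
For $s=T$, the identities follow from the definitions and Lemma~\ref{dpp}. Let $s<T$ and $c=\FF(\rho)$, and take a control with flow $\rho$. The martingale property \eqref{mp} after time $s$ is preserved under conditioning on the past of $B$ up to time $s$; see \cite[Section 1.2]{SV}. Thus, for almost every past $\omega$, the continuation $\rho^{s,\omega}$ belongs to $\cK(s,m_s(\omega))$. Also, $c^{s,\omega}=\FF(\rho^{s,\omega})$. By Lemma~\ref{dpp},
\begin{equation}\label{cont}
\lla c^{s,\omega},\rho^{s,\omega}\rra\geq\la V_s[c^{s,\omega}],m_s(\omega)\ra .
\end{equation}
Using the optimality of $\rho$, then \eqref{cont}, and then \eqref{dppeq}, we find
\[
\la V_{t_0}[c],m_0\ra=\lla c,\rho\rra\geq\E\Big[\int_{t_0}^s\la F(\rho_t),\rho_t\ra\dd t+\la V_s[c^{s,B}],m_s\ra\Big]\geq\la V_{t_0}[c],m_0\ra .
\]
Hence, equality holds in \eqref{cont} almost surely. This means that $\rho^{s,\omega}$ is an equilibrium, so $V_s[c^{s,B}]=U(s,\cdot,m_s)$ by Lemma~\ref{value}. Now \eqref{flow1} follows from the last display, and \eqref{flow2} follows from \eqref{dppeq}.

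For every control, the expected distance traveled between $t_0$ and $s$ is at most $C\sqrt{s-t_0}$. The same bound holds for the expected $1$-Wasserstein distance from $m_s$ to $m_0$. Thus, \eqref{flow2} and Lemma~\ref{value} show that $U(t_0,x,m_0)-U(s,x,m_0)\to0$ uniformly as $s-t_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
\emph{(Existence)} The function $U$ of Lemma~\ref{value} is defined everywhere by Theorem~\ref{T3}. It is continuous and satisfies (D1). Suppose that $\Phi-\psi$ has a local minimum at $(t_0,m_0,y)$, and fix $\alpha\in\cP(A)^N$. Let $\rho$ be an equilibrium from $(t_0,m_0)$, and let $\Xi$ be the process of Lemma~\ref{ito}. We apply \eqref{flow2} to each $Y^i$, multiply by $w_i\geq0$, and subtract from \eqref{flow1}. This gives
\[
\Phi(\Xi_{t_0})\geq\E\Big[\int_{t_0}^{t_0+h}\la F(\rho_t),\rho_t-\eta_{Y_t,\alpha}\ra\dd t+\Phi(\Xi_{t_0+h})\Big].
\]
Since $\Phi-\psi$ is bounded, the exit estimate in Lemma~\ref{ito} gives $\E(\Phi-\psi)(\Xi_{t_0+h})\geq(\Phi-\psi)(\Xi_{t_0})-Ch^2$. Let $\Theta(t,\rho,y)$ be the left-hand side of \eqref{D2}, with $m$ equal to the first marginal of $\rho$. By the identity in Lemma~\ref{ito},
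\begin{equation}\label{Theta}
\E\int_{t_0}^{t_0+h}\Theta(t,\rho_t,Y_t)\dd t\leq Ch^2 .
\end{equation}
The function $\Theta$ is bounded and continuous, and $\cQ$ is compact. If $\Theta(t_0,\cdot,y)$ were positive on $\Gamma(m_0)$, the integrand in \eqref{Theta} would have a positive lower bound while $\Xi_t$ stays near $\Xi_{t_0}$. This contradicts \eqref{Theta} for small $h$. Hence, (D2) holds.

\emph{(Uniqueness)} Let $U'$ be a continuous weak solution. By Corollary~\ref{cor}, $U'(t,\cdot,m)=U(t,\cdot,m)$ whenever $0<t<T$ and $m$ has full support. Such pairs $(t,m)$ are dense, so $U'=U$.
\end{proof}

The existence part of Theorem~\ref{T2} rests on the following stability property.

\begin{proposition}\label{stable}
Let $(b_n,\sigma_n,\beta_n,F_n,G_n)$ satisfy Assumptions~\ref{A1}--\ref{A3} with a common Lipschitz constant, and suppose that they converge uniformly to $(b,\sigma,\beta,F,G)$. Let $U_n$ be the solutions given by Theorem~\ref{T1}. Then, along a subsequence, the graphs of $(t,m)\mapsto U_n(t,\cdot,m)$ converge in the Hausdorff distance to the graph of a weak solution for the limiting data. If these data satisfy Assumption~\ref{A3}, the whole sequence converges uniformly to their continuous weak solution.
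\end{proposition}

\begin{proof}
By the first paragraph of the proof of Lemma~\ref{value}, the graphs lie in one compact set. Thus, a subsequence converges to the compact graph of a map $\cU$ with nonempty values. By \eqref{flow2} with $s=T$, we have $\|U_n(t,\cdot,m)-G_n(m)\|_\infty\to0$ as $t\to T$, uniformly in $n$ and $m$. Hence, (D1) holds.

Fix the weights, and define $\Phi_n$ and $\Phi$ by \eqref{Phi}. The convergence of the graphs implies that $\liminf\Phi_n(p_n)\geq\Phi(p)$ whenever $p_n\to p$, and that $\Phi_n(p_n)\to\Phi(p)$ for some such sequence. Suppose that $\Phi-\psi$ has a local minimum at $p=(\bar t,\bar m,\bar y)$. We make this minimum strict by subtracting from $\psi$ the regular function
\[
\chi(t,y)+\sum_j\gamma_j\la e_j,m-\bar m\ra^4 .
\]
Here, $(e_j)$ is the trigonometric basis, the numbers $\gamma_j>0$ decay rapidly, and $\chi\in C_b^\infty$ is positive except at $(\bar t,\bar y)$, where it vanishes to fourth order. This does not change \eqref{D2} at $p$. Now $\Phi_n-\psi$ has local minima at points $(t_n,m_n,y_n)\to p$. For fixed $\alpha$, condition (D2) gives $\rho_n\in\Gamma(m_n)$. Any limit point of $\rho_n$ belongs to $\Gamma(\bar m)$ and satisfies \eqref{D2} at $p$.

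Finally, suppose that $F$ and $G$ satisfy Assumption~\ref{A3}. For each $\delta$, inequality \eqref{strict} for $F$ implies the same inequality for $F_n$, with $2\delta$ in place of $\delta$ and the same $C_\delta$, for all but finitely many $n$. The same is true for $G_n$. Hence, the constants in \eqref{strict} can be chosen independently of $n$, and the proofs of Lemmas~\ref{value} and \ref{flow} show that $(U_n)$ is equicontinuous. Every uniform limit point is a continuous weak solution, and Theorem~\ref{T1} identifies it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $(e_j)$ be dense in the unit ball of $C(\Td\times A)$. Set $F_n(\rho)=F(\rho)+n^{-1}\sum_j2^{-j}\la e_j,\rho\ra e_j$, and define $G_n$ in the same way. These maps are strictly monotone. Thus, Proposition~\ref{stable} gives a weak solution.

For $t=T$, the remaining assertions follow from (D1). Let $t\in(0,T)$, and let $\bar u$ be the value of an equilibrium from $(t,\frac12(m+m'))$. By \eqref{minty},
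\[
\la u-\bar u,m-m'\ra\geq0\quad\text{and}\quad\la\bar u-u',m-m'\ra\geq0 .
\]
Adding these inequalities gives \eqref{related}.

Applying \eqref{related} also to the pairs $(\cU,\cU)$ and $(\cU',\cU')$, we see that $\mathcal S(m)=\cU(t,m)\cup\cU'(t,m)$ is monotone. By Fort's theorem \cite{Fo}, an upper semicontinuous map with compact values in a metric space is lower semicontinuous on a residual set. This applies to $\mathcal S$. If both solutions are continuous, then $\mathcal S$ is lower semicontinuous everywhere. Let $m$ be a point of lower semicontinuity, let $u,u'\in\mathcal S(m)$, and let $x\in\Td$. There are $u_\tau\in\mathcal S(m+\tau(\delta_x-m))$ with $u_\tau\to u$ as $\tau\downarrow0$. Monotonicity gives $\la u_\tau-u',\delta_x-m\ra\geq0$, and so $\la u-u',\delta_x-m\ra\geq0$. Exchanging $u$ and $u'$, we obtain $(u-u')(x)=\la u-u',m\ra$ for all $x$.
\end{proof}

\section{Regular solutions to Problem~\ref{P1}}\label{Sreg}

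We now check that Definition~\ref{def} is consistent with \eqref{master}. The uniqueness of the minimizer in part (b) below is the usual condition under which the master equation is written in terms of derivatives of a Hamiltonian.

\begin{proposition}\label{consistent}
Let $U$ be regular.
\begin{itemize}
\item[(a)] If $U$ solves Problem~\ref{P1} pointwise, then it is a weak solution.
\item[(b)] Suppose that Assumptions~\ref{A1}--\ref{A3} hold and that $U$ is a weak solution. Suppose also that $\beta$ does not depend on $a$, or that $R_\rho(x,\cdot)$ has a unique minimizer for all $(t,x,m)$ and $\rho\in\Gamma(m)$. Then $U$ solves Problem~\ref{P1} pointwise.
\end{itemize}
\end{proposition}

\begin{proof}
The function $\Phi=\la U,m-\nu_y\ra$ is regular, and the product rule gives
\begin{equation}\label{product}
(\partial_t+\cL^{\rho,\alpha})\Phi+\la F(\rho),\rho-\eta_{y,\alpha}\ra=\la R_\rho,\rho-\eta_{y,\alpha}\ra\quad\text{for }\rho\in\Gamma(m).
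\end{equation}

(a) Suppose that $\Phi-\psi$ has a local minimum at $(t_0,m_0,y)$, and let $\rho\in\Gamma(m_0)$ satisfy \eqref{master}. Consider the control whose mixed action is constant in time and equal to the disintegration of $\rho$ at $X_{t_0}$. Its flow satisfies $\rho_t\to\rho$ as $t\downarrow t_0$. By Lemma~\ref{ito}, $(\partial_t+\cL^{\rho,\alpha})(\Phi-\psi)\geq0$ at the minimum. The right-hand side of \eqref{product} is nonpositive by \eqref{master}, so \eqref{D2} holds.

(b) Fix $(t,m)$, where $m$ has full support. Taking $\psi=\Phi$ in (D2) and using \eqref{product}, we get $\min_{\rho\in\Gamma(m)}\la R_\rho,\rho-\eta\ra\leq0$ for every finitely supported measure $\eta\geq0$ on $\Td\times A$. These measures form a convex cone, and the probability measures on $\Gamma(m)$ form a compact convex set. By the minimax theorem \cite{Si}, there is a probability measure $\pi$ on $\Gamma(m)$ such that
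\[
\int\la R_\rho,\rho\ra\dd\pi\leq\la\bar R,\eta\ra\quad\text{for all such }\eta,\qquad\text{where }\bar R=\int R_\rho\dd\pi .
\]
Hence, $\bar R\geq0$ and $\int\la R_\rho,\rho\ra\dd\pi\leq0$. With $\bar\rho=\int\rho\dd\pi$, it follows that
\begin{equation}\label{double}
\frac12\iint\la R_\rho-R_{\rho'},\rho-\rho'\ra\dd\pi\dd\pi=\int\la R_\rho,\rho\ra\dd\pi-\la\bar R,\bar\rho\ra\leq-\la\bar R,\bar\rho\ra\leq0 .
\end{equation}
Since $\rho$ and $\rho'$ have the same first marginal, the integrand on the left equals
\[
\la F(\rho)-F(\rho'),\rho-\rho'\ra+\iint q(x)q(\xi)^\top:D_xD_mU(t,x,m)(\xi)\dd m(x)\dd m(\xi),
\]
where $q\,m$ is the first marginal of $\beta\,(\rho-\rho')$. The second term is nonnegative. To see this, apply the monotonicity of $U$ (Theorem~\ref{T1} and Lemma~\ref{value}) to $m$ and its image under $x\mapsto x+\tau q_l(x)$, where $q_l$ is a column of $q$; then divide by $\tau^2$ and let $\tau\to0$.

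Thus, equality holds throughout \eqref{double}. So $\la\bar R,\bar\rho\ra=0$ and, by Assumption~\ref{A3}, $F$ is constant on the support of $\pi$. The nonnegative function $\rho\mapsto\la F(\bar\rho)-F(\rho),\bar\rho-\rho\ra$ then has zero $\pi$-mean, so this constant is $F(\bar\rho)$.

Consequently, $\bar R-R_{\bar\rho}$ comes only from the term with $D^2_{mm}U$, and it does not depend on $a$. If $\beta$ does not depend on $a$, this difference vanishes. In the other case, $\bar\rho$ is carried by the graph of the unique minimizer of $R_{\bar\rho}(x,\cdot)$. The same is then true of $\pi$-a.e.~$\rho$, so $\pi=\delta_{\bar\rho}$. In both cases, $R_{\bar\rho}\geq0$ and $\la R_{\bar\rho},\bar\rho\ra=0$. Since $m$ has full support, \eqref{master} follows by continuity in $x$. For general $m$, we approximate by measures with full support and use the compactness of $\cQ$.
\end{proof}

\section{Final remarks}\label{Sfinal}

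\subsection{Games with finitely many players}
Although our construction uses mixed actions, $U$ describes large games with ordinary controls. Fix $t_0<T$ and points $x_1^N,\dots,x_N^N\in\Td$ whose empirical measures converge to $m_0$. On a filtered space with a Brownian motion $(B,W^1,\dots,W^N)$, player $i$ chooses a progressively measurable process $a^i$ in $A$. The state $X^i$ solves \eqref{sde} from $x_i^N$ with $W=W^i$, and the player pays
\[
J_i=\E\Big[\int_{t_0}^TF(X_t^i,a_t^i,\rho_t^N)\dd t+G(X_T^i,m_T^N)\Big],\qquad\rho_t^N=\frac1N\sum_{j=1}^N\delta_{(X_t^j,a_t^j)},
\]
where $m^N_t$ is the first marginal of $\rho^N_t$. A profile is an open-loop $\eps$-Nash equilibrium if no player can gain more than $\eps$ while the other processes $a^j$ stay fixed.

\begin{theorem}\label{T4}
Suppose that Assumptions~\ref{A1}--\ref{A3} hold. Then there are open-loop $\eps_N$-Nash equilibria with $\eps_N\to0$. Along every such sequence, $\max_i|J_i-U(t_0,x_i^N,m_0)|\to0$.
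\end{theorem}

\begin{proof}
Let $\bar\rho$ be an equilibrium from $(t_0,m_0)$, with cost $c$ and value $u$. We use $\lla\cdot,\cdot\rra$, $\|\cdot\|$, and strong convergence also for processes on the space of the game.

\emph{Step 1: there are profiles $\tilde a$ whose empirical flows $\tilde\rho^N$ converge strongly to $\bar\rho$.}
Consider solutions of \eqref{sde} in which a label $\iota$ is drawn from a finite set, jointly with $X_{t_0}$, and the action is a nonanticipative function of $(\iota,W,B)$. Their flows form a convex set $\cK_0\subset\cK(t_0,m_0)$. The cost of a fixed action process is continuous in the initial point. Thus, Lemma~\ref{dpp} and a finite covering of $\Td$ give
\[
\inf_{\rho\in\cK_0}\lla c',\rho\rra=\la V_{t_0}[c'],m_0\ra\leq\lla c',\bar\rho\rra\quad\text{for all }c'\in\cY .
\]
Let $(e_j)$ and $(e'_j)$ be dense in the unit balls of $C(\Td\times A)$ and $C(\Td)$. The map $\rho\mapsto(2^{-j}\la e_j,\rho_t\ra,2^{-j}\la e'_j,m_T\ra)_j$ embeds the flows affinely into a Hilbert space of adapted $\ell^2$-valued processes and terminal variables. Each continuous linear functional on this space is given by some $c'\in\cY$. By the Hahn--Banach theorem, $\bar\rho$ lies in the strong closure of $\cK_0$.

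Given a flow in $\cK_0$, we assign labels $\iota_i$ to the players so that the empirical law of $(x_i^N,\iota_i)$ converges to the law of $(X_{t_0},\iota)$. This is done by matching proportions on small cells with $m_0$-null boundaries. The players are then independent given $B$. By the variance bound used in Proposition~\ref{key} and the continuity in the initial point, their empirical flows converge strongly to the given flow. A diagonal argument completes this step.

\emph{Step 2: existence.}
Let $J_i^c(a^i)$ be the expected cost of player $i$ when the cost is $c$. Then $J_i^c(a^i)\geq u(x_i^N)$ for every $a^i$. By Step~1, the average of $J_i^c(\tilde a^i)-u(x_i^N)$ tends to $\lla c,\bar\rho\rra-\la u,m_0\ra=0$. After giving nearly optimal controls to $o(N)$ players, we may assume that these differences tend to zero uniformly in $i$; we still have $\tilde\rho^N\to\bar\rho$. By uniform continuity, a deviation of one player changes $F$ and $G$ by $o(1)$ in the supremum norm. Since $\|\FF(\tilde\rho^N)-c\|\to0$, the profile $\tilde a$ is an $o(1)$-Nash equilibrium.

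\emph{Step 3: convergence.}
This step is the Lasry--Lions computation. Take any $o(1)$-Nash equilibria, with empirical flows $\rho^N$, and set $c^N=\FF(\rho^N)$. We let each player in turn deviate to $\tilde a^i$ and average over $i$. This gives $\lla c^N,\rho^N-\tilde\rho^N\rra\leq o(1)$. Because $c^N$ takes values in fixed compact sets, we may replace $\tilde\rho^N$ by $\bar\rho$. Averaging $J_i^c(a^i)\geq u(x_i^N)$ gives $\lla c,\rho^N-\bar\rho\rra\geq-o(1)$. Hence, $\lla c^N-c,\rho^N-\bar\rho\rra\leq o(1)$, and \eqref{strict} yields $\|c^N-c\|\to0$. Therefore, uniformly in $i$,
\[
u(x_i^N)-o(1)\leq J_i\leq J_i^c(\tilde a^i)+o(1)\leq u(x_i^N)+o(1).\qedhere
\]
\end{proof}

\subsection{Scope of the method}
We used that the dynamics do not depend on the population, which makes the set of flows convex. We also used that the states and actions range over compact sets and that the costs are continuous for weak convergence. Thus, unbounded actions and costs that depend pointwise on the density are not covered. The exact equilibria of Theorem~\ref{T3} may use mixed actions, and Theorem~\ref{T4} makes no claim about closed-loop equilibria.

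\end{document}
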